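\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbf R}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\Ent}{\operatorname{Ent}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{THE SHARP EXPONENT IN THE QUOTIENT OF SUBSPACE THEOREM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two applications of the low $M^{\ast}$-estimate show that every
$n$-dimensional normed space has a quotient of a subspace, of dimension
at least $(1-\theta)n$, whose distance from Euclidean space is at most
$C\theta^{-1}\log(e/\theta)$. We prove that the exponent of $\theta$ is
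optimal: in some spaces every such quotient has distance at least
$c\min\{\sqrt n,\theta^{-1}\log^{1/2}(e/\theta)\}$. In particular, the
removal of $\sqrt{n\log n}$ dimensions need not improve John's bound.
A matching upper estimate shows that this is the exact order for spaces
with a 1-unconditional basis. We also prove the bound
$C\theta^{-1}\log^2(e/\theta)$ for convex bodies with no symmetry. It
follows from an elementary, dimension-free $MM^{\ast}$-estimate for such
bodies.
\end{abstract}

\maketitle

\section{Introduction}

{\it Notation}. We write $|\cdot|$ for the Euclidean norm of $\R^n$,
$D_n$ for its unit ball and ${\mathcal P}_F$ for the orthogonal projection
onto a subspace $F$. The support function of a convex body $K$ is $h_K$,
and
$$w(K)=\E\,h_K(g),$$
where $g$ is a standard Gaussian vector. If $0$ is an interior point of
$K$, the polar body is $K^o$. The ratio $w(K)w(K^o)/n$ is equivalent, up
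to absolute constants, to the usual product $M_KM_{K^o}$.

Let $d(K)$ be the least $d$ such that
$z+{\mathcal E}\subseteq K\subseteq z+d{\mathcal E}$ for a point $z$ and
a centered ellipsoid ${\mathcal E}$. For the unit ball of a normed space
$X$, this is the Banach--Mazur distance $d(X)$ of $X$ from Euclidean
space. John's theorem gives $d(K)\leq n$, and $d(X)\leq\sqrt n$.
For $\dim X=n$ and $1\leq k<n$ we set
$$q(X,k)=\min\{d(Y): Y\ \hbox{is a quotient of a subspace of }X,\
\dim Y\geq n-k\}.$$

\medskip

{\it Results}. The low $M^{\ast}$-estimate of Milman, in the form due to
Pajor and Tomczak-Jaegermann \cite{PT} and Gordon \cite{Go}, is the
following statement (see also \cite[Section 9.4]{Ve}). If $K\subset\R^n$
is a convex body containing $0$, and $Z$ is a Haar-distributed subspace
of dimension $\ell$, $1\leq\ell<n$, then with probability at least $3/4$,
\begin{equation}\label{low}
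K\cap Z^{\perp}\subseteq \frac{C\,w(K)}{\sqrt{\ell}}\,D_n .
\end{equation}
The non-symmetric case follows by passing to $K-K$.
For $\ell=\theta n$ the loss in \eqref{low} is $\theta^{-1/2}$.
Giannopoulos and Milman \cite{GM1} asked how much of this dependence
survives on coordinate subspaces, and showed that for ellipsoids it
survives up to a logarithm. Here we study the dependence on $\theta$ in
the first application of \eqref{low} which they mention.

\begin{thmA}[Quotient of subspace theorem; \cite{Mi}, {\cite[Chapter 8]{P1}}]
For every $n$-dimensional normed space $X$ and every $1\leq k<n$,
$$q(X,k)\leq C\,\frac nk\,\log\Big(\frac{en}{k}\Big).$$
\end{thmA}

The factor $n/k$ appears because \eqref{low} is used once for the body
and once for its polar. It is not clear that both losses should be
necessary. The Euclidean structure may be chosen to depend on $k$, and at
the endpoint $k=1$ John's theorem gives $\sqrt n$ rather than $n$.
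Moreover, for $\ell_1^n$ and $\ell_\infty^n$ the results of Kashin
\cite{Ka} and Garnaev and Gluskin \cite{GG} give
$q(X,k)\leq C\sqrt{(n/k)\log(en/k)}$. Both facts suggest the exponent
$1/2$. We show that the correct exponent is $1$. We know of no earlier
lower bound with an exponent greater than $1/2$. Put
$$\omega(n,k)=\min\Big\{\sqrt n,\ \frac nk\,
\log^{1/2}\Big(\frac{en}{k}\Big)\Big\}.$$

\begin{thmB}[Lower bound]
For all $1\leq k<n$ there is an $n$-dimensional space $X$, with a
1-unconditional basis, such that $q(X,k)\geq c\,\omega(n,k)$.
\end{thmB}

This is proved in Section 2. Thus the better of Milman's and John's
estimates is optimal for every $n$ and $k$, up to a factor
$\log^{1/2}(en/k)$. For $k\leq\sqrt{n\log n}$ the largest value of
$q(X,k)$ has order exactly $\sqrt n$.

In Section 3 we show that the lower bound, including its logarithm, is
exact in the class to which the examples belong.

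\begin{thmC}[Unconditional spaces]
If $X$ is $n$-dimensional and has a 1-unconditional basis, then
$q(X,k)\leq C\,\omega(n,k)$ for all $1\leq k<n$.
\end{thmC}

For arbitrary normed spaces we do not know whether the right power of the
logarithm is $1/2$, $1$, or something in between; see Remark \ref{gap}.

In Section 4 we obtain the exponent $1$ without any symmetry.

\begin{thmD}[General convex bodies]
Let $K$ be a convex body in $\R^n$ and $1\leq k<n$. There is a convex
body $L$ of dimension at least $n-k$, which is an affine image of an
affine section of $K$, such that
$$d(L)\leq C\,\frac nk\,\log^2\Big(\frac{en}{k}\Big).$$
\end{thmD}

Non-symmetric forms of Theorem A go back to Milman and Pajor \cite{MP}
and Rudelson \cite{Ru}; see also Vritsiou \cite{Vr}. The usual proof of
Theorem A needs Pisier's estimate $MM^{\ast}\leq C\log(2d(X))$, in which
the distance replaces the dimension. We supply a substitute.

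\begin{thmE}[Dimension-free $MM^{\ast}$-estimate]
Let $K\subset\R^n$ be a convex body whose mean width is minimal among its
volume preserving linear images. After a translation of $K$,
$$w(K)\,w(K^o)\leq 8n\,\lceil\log_2(4d(K))\rceil^2 .$$
\end{thmE}

Bizeul and Klartag \cite{BK} recently proved a polylogarithmic
$MM^{\ast}$-estimate for all convex bodies, and Bizeul \cite{Bi} obtained
the optimal order $\log n$; see also \cite{PP}. When $d(K)$ is a power of
$n$, Theorem E is weaker than \cite{Bi}. Its features are the absence of
$n$ from the logarithm, which Theorem D requires, and a short proof
using only convexity and Markov's inequality for polynomials.

\medskip

All spaces are real. The letters $c,C,C_1,\ldots$ stand for positive
absolute constants whose values may vary. For $|\rho|<1$, the symbol
$\E_\rho$ denotes expectation over $(x,y)=(g,\rho g+\sqrt{1-\rho^2}\,g')$,
where $g'$ is an independent copy of $g$.

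\section{Lower bound: mixed sums of cubes and cross-polytopes}

We must exclude all Euclidean structures at once, so we work with a
factorization constant. Let $K$ be a symmetric convex body in $\R^N$, and
let $E,E'$ be subspaces. Define $\Gamma(K;E,E')$ as the infimum of
$$\sup_{x\in K\cap E}|Ax|\ \cdot\sup_{y\in K^o\cap E'}|A'y|$$
over all linear maps $A,A'$, from $E$ and $E'$ into a common Euclidean
space, which satisfy
$$\langle Ax,A'y\rangle=\langle x,y\rangle\qquad(x\in E,\ y\in E').$$

\begin{lemma}\label{fact}
Let $K$ be the unit ball of $X$. There are subspaces $E,E'$, each of
codimension at most $k$, with $\Gamma(K;E,E')\leq q(X,k)$.
\end{lemma}

\begin{proof}
Let $Y=E/F$ attain $q(X,k)$, and put $E'=F^{\perp}$. Both codimensions are
at most $k$. Choose an isomorphism $U$ of $Y$ onto Euclidean space with
$\|U\|\,\|U^{-1}\|=d(Y)$. Let $A$ be the quotient map followed by $U$.
Each $y\in E'$ induces a functional $\tilde y$ on $Y$ of norm at most
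$\|y\|_{X^{\ast}}$, and we set $A'y=(U^{-1})^{\ast}\tilde y$.
\end{proof}

Let $\xi$ be a random vector in $\R^N$ with finitely many values. We call
$\xi$ {\it $(R,k)$-incompressible} if
\begin{itemize}
\item[(i)] $\E\,\xi\xi^T=(R^2/N)I$;
\item[(ii)] $\E\,|\E(\xi\mid J)|^2\leq R^2/100$ whenever $J$ is a
function of $\xi$ with at most $e^{4k}$ values.
\end{itemize}

The next lemma moves such a vector into a given subspace. Its pigeonhole
step is of the kind used to bound Gelfand widths from below by entropy,
as in \cite{GG}. The additional point is that the correlation with $\xi$
is kept in the Hilbert--Schmidt norm.

\begin{lemma}\label{main}
Suppose that $K\subseteq RD_N$ and $K^o\subseteq R'D_N$. Suppose also
that $K$ supports an $(R,k)$-incompressible vector $\xi$, and that $K^o$
supports an $(R',k)$-incompressible vector $\xi'$. Then
$$\Gamma(K;E,E')\geq RR'/8$$
for all subspaces $E,E'$ of codimension at most $k$.
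\end{lemma}

\begin{proof}
Let $\pi:\R^N\to\R^N/E$ be the quotient map. By the volume argument,
$\pi K$ is covered by at most $41^k\leq e^{4k}$ translates of
$\frac1{20}\pi K$. Let $J$ be the index of the first translate which
contains $\pi\xi$, and put $\bar\xi=\E(\xi\mid J)$. By convexity,
$\bar\xi\in K$ and $\pi\bar\xi$ lies in the same translate as $\pi\xi$.
Hence we can choose $e=e(\xi)\in\frac1{10}K$ with
$\pi e=\pi(\xi-\bar\xi)$. The vector $\eta=\xi-\bar\xi-e$ satisfies
\begin{equation}\label{eta}
\eta\in E\cap\tfrac{21}{10}K,\qquad
(\E|\xi-\eta|^2)^{1/2}\leq\frac R{10}+\frac R{10}=\frac R5 .
\end{equation}

By (i), the coordinates of $\zeta=\sqrt N\,\xi/R$ are orthonormal random
variables. Bessel's inequality and \eqref{eta} give
$$\E\,\eta\zeta^T=R\Big(\frac I{\sqrt N}-\Delta\Big),\qquad
\|\Delta\|_{\HS}\leq\frac15 .$$
Construct $\eta'\in E'\cap\frac{21}{10}K^o$ and $\zeta'$ from $\xi'$ in
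the same way. Since $\|I/\sqrt N\|_{\HS}=1$,
\begin{equation}\label{below}
\sum_{i=1}^N\langle\E\,\zeta_i\eta,\E\,\zeta_i'\eta'\rangle
\geq RR'\Big(1-\frac25-\frac1{25}\Big)=\frac{14}{25}RR'.
\end{equation}

Now let $A,A'$ be as in the definition of $\Gamma$. By linearity, the
left side of \eqref{below} equals
$\sum_i\langle\E\,\zeta_iA\eta,\E\,\zeta_i'A'\eta'\rangle$. By the
Cauchy--Schwarz and Bessel inequalities, this is at most
$$(\E|A\eta|^2)^{1/2}(\E|A'\eta'|^2)^{1/2}\leq
\Big(\frac{21}{10}\Big)^2\sup_{K\cap E}|Ax|\,\sup_{K^o\cap E'}|A'y| .$$
It remains to note that $\frac{14}{25}(\frac{10}{21})^2>\frac18$.
\end{proof}

We apply the lemma to $\ell_2^m(\ell_1^a(\ell_\infty^b))$. Alternating
$\ell_1$ and $\ell_\infty$ sums were used as extremal examples in
\cite{FLM}. A vector of this space consists of $m$ matrices, each with
$a$ rows of length $b$. The norm and its dual are
$$\|x\|^2=\sum_{l\leq m}\Big(\sum_{i\leq a}\max_{j\leq b}|x_{lij}|\Big)^2,
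\qquad
\|y\|_{\ast}^2=\sum_{l\leq m}\Big(\max_{i\leq a}\sum_{j\leq b}|y_{lij}|\Big)^2.$$

\begin{lemma}\label{example}
Let $K$ be the unit ball of this space. Assume that $\log b\geq200$,
$a\log b\geq b$ and $k\leq mb/800$. Then
$\Gamma(K;E,E')\geq\sqrt{ab}/8$ for all subspaces $E,E'$ of codimension
at most $k$.
\end{lemma}

\begin{proof}
Here $N=mab$, $K\subseteq\sqrt b\,D_N$ and $K^o\subseteq\sqrt a\,D_N$.
Define two random arrays, with all choices uniform and independent. To
form $s$, choose one row in each matrix and fill it with signs. To form
$s'$, choose one entry in each row of each matrix and place a sign there.
All other entries are zero. Then $\xi=s/\sqrt m\in K$ and
$\xi'=s'/\sqrt m\in K^o$. They satisfy (i) with $R=\sqrt b$ and
$R'=\sqrt a$, respectively.

To check (ii), we use the following observation. Let $v$ be a random
vector, and let $J$ take at most $e^{4k}$ values $j$. Suppose that fixed
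vectors $u_j$ and numbers $\psi_j$ satisfy
$\E e^{\langle u_j,v\rangle}\leq e^{\psi_j}$. Then
$\E e^{\langle u_J,v\rangle-\psi_J}\leq e^{4k}$, so Jensen's inequality
gives
\begin{equation}\label{jensen}
\E\langle u_J,v\rangle\leq4k+\E\,\psi_J .
\end{equation}

First condition on the rows chosen for $s$. The nonzero entries are then
independent signs, so we may take $\psi_j=|u_j|^2/2$. Let $\bar s$ be
the conditional expectation of $s$ given $J$ and these rows. With
$u_J=\bar s$, inequality \eqref{jensen} gives
$\E|\bar s|^2\leq4k+\frac12\E|\bar s|^2$. Consequently,
$$\E|\E(\xi\mid J)|^2\leq\frac{\E|\bar s|^2}m\leq\frac{8k}m\leq\frac b{100}.$$

Next let $\bar s'=\E(s'\mid J)$, where $J$ is now a function of $\xi'$.
Each row of $\bar s'$ has $\ell_1$-norm at most $1$. For any $t\in\R^b$
with $\|t\|_1\leq1$, convexity gives
$$\frac1b\sum_{j\leq b}\cosh(t_j\log b)\leq\frac1b\sum_{j\leq b}b^{|t_j|}
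\leq\frac1b\sum_{j\leq b}\big(1+(b-1)|t_j|\big)\leq2 .$$
The $ma$ rows of $s'$ are independent. We may therefore use
\eqref{jensen} with $u_J=(\log b)\bar s'$ and $\psi_J=ma\log2$. Since
$k\leq ma\log b/800$, we obtain
$$\E|\E(\xi'\mid J)|^2\leq\frac{4k}{m\log b}+\frac{a\log2}{\log b}
\leq\frac a{100}.$$
Lemma \ref{main} completes the proof.
\end{proof}

\begin{theorem}\label{lower}
For all $1\leq k<n$ there is an $n$-dimensional space $X$ with a
1-unconditional basis and $q(X,k)\geq c\,\omega(n,k)$.
\end{theorem}

\begin{proof}
Put $\kappa=\max\{k,\sqrt{n\log n}\}$ and $t=n/\kappa$. Then
$$\omega(n,k)\leq2t\log^{1/2}(et).$$
This is clear if $\kappa=k$. Otherwise it follows from
$t=\sqrt{n/\log n}\geq n^{1/4}$. As $q(X,k)\geq1$, we may assume that $t$
exceeds a large absolute constant. With $c_0=1/3200$, set
$$b=\lfloor c_0t\log t\rfloor,\qquad a=\lceil b/\log b\rceil,\qquad
m=\lfloor n/(ab)\rfloor .$$
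For large $t$ we have $\log b\geq200$, $t\leq b\leq t^2$ and
$c_0t/4\leq a\leq2c_0t$. Also $ab\leq t^2\log t\leq n$, because
$t^2\leq n/\log n$. Hence $m\geq1$ and
$$mb\geq\frac n{2a}\geq\frac{\kappa}{4c_0}\geq800k .$$

Let $X$ be the $\ell_2$-sum of $X_0=\ell_2^m(\ell_1^a(\ell_\infty^b))$
and $\ell_2^{n-mab}$. Take $E,E'$ from Lemma \ref{fact}. Their
intersections with $X_0$ and $X_0^{\ast}$ have codimension at most $k$ in
those spaces, and restricting $A,A'$ to these intersections does not
increase either supremum. By Lemma \ref{example},
$$q(X,k)\geq\sqrt{ab}/8\geq c\,t\log^{1/2}(et).\qedhere$$
\end{proof}

\begin{remark}
The proof also shows that no position improves the low
$M^{\ast}$-estimates for a body and its polar at the same time. Let $n$
be large and $k\leq cn$, and let $K$ be any linear image of the ball
constructed above. If $E,E'$ have codimension at most $k$, then
$$\operatorname{diam}(K\cap E)\cdot\operatorname{diam}(K^o\cap E')
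\geq c\,\omega(n,k).$$
Indeed, $\Gamma$ is invariant under a simultaneous linear change of $K$
and $E$, with the dual change of $E'$, and we may take $A,A'$ to be the
inclusion maps.
\end{remark}

\section{Unconditional case: the exact order}

Both upper bounds use the following standard way of combining a section
with a projection.

\begin{lemma}\label{two}
Let $0$ be an interior point of the convex body $K\subset\R^n$. Let
$Z_1\perp Z_2$ be subspaces such that
$$K\cap Z_1^{\perp}\subseteq RD_n,\qquad K^o\cap Z_2^{\perp}\subseteq R'D_n.$$
Put $F=(Z_1+Z_2)^{\perp}$ and $L={\mathcal P}_F(K\cap Z_1^{\perp})$. Then
$d(L)\leq RR'$.
\end{lemma}

\begin{proof}
Clearly $L\subseteq RD_n$. The polar of $L$ in $F$ is
$$F\cap{\mathcal P}_{Z_1^{\perp}}(K^o)={\mathcal P}_F(K^o\cap Z_2^{\perp}),$$
which is contained in $R'D_n$.
\end{proof}

If $2\ell<n$, a random orthogonal pair $Z_1,Z_2$ of $\ell$-dimensional
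subspaces has Haar-distributed marginals. We may thus apply \eqref{low}
to one body with $Z_1$ and to another with $Z_2$; both conclusions hold
with positive probability.

We next need a correlation inequality. For a bounded measurable
$u\geq0$ with $\E u>0$, where $\E u=\E u(g)$, write $\bar u=u/\E u$ and
$$b_u=\E\,\bar u(g)g,\qquad\Ent u=\E\,\bar u\log\bar u .$$
The following lemma is closely related to the inequality of Chakrabarti
and Regev \cite{CR} for symmetric sets. We derive it from the properties
of the F\"ollmer drift proved by Lehec \cite{Le}.

\begin{lemma}\label{corr}
For such functions $u,v$ and $0<\rho<1$,
$$\rho\langle b_u,b_v\rangle\leq(1-\rho^2)\log\E_\rho\,\bar u(x)\bar v(y)
+2\rho^2(\Ent u+\Ent v).$$
\end{lemma}

\begin{proof}
By approximation, we may assume that $u,v$ are smooth, bounded away from
zero, have bounded derivatives, and have mean $1$. Let $B,B'$ be standard
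Brownian motions in $\R^n$ with $d[B_i,B_j']=\rho\,\delta_{ij}\,dt$. Put
$u_t(z)=\E\,u(z+\sqrt{1-t}\,g)$ and solve
$$dX_t=\alpha_t\,dt+dB_t,\qquad\alpha_t=\nabla\log u_t(X_t),\qquad X_0=0 .$$
The standard facts about this process are the following \cite{Le}. The
vector $X_1$ has density $u$ with respect to Gaussian measure. The drift
is a martingale, $\alpha_t=b_u+\int_0^t\sigma_s\,dB_s$, and
$\Ent u=\frac12\int_0^1\E|\alpha_t|^2dt$. Define $X',\alpha',\sigma'$ in
the same way from $v$ and $B'$, and put $S=\Ent u+\Ent v$.

By the It\^o isometry,
\begin{align*}
\E\langle\alpha_t,\alpha_t'\rangle
&=\langle b_u,b_v\rangle+\rho\int_0^t\E\langle\sigma_s,\sigma_s'\rangle_{\HS}\,ds\\
&\geq\langle b_u,b_v\rangle-\frac\rho2\big(\E|\alpha_t|^2+\E|\alpha_t'|^2\big).
\end{align*}
Hence $\int_0^1\E\langle\alpha_t,\alpha_t'\rangle dt\geq
\langle b_u,b_v\rangle-\rho S$. By Girsanov's theorem, the relative
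entropy of $(X_1,X_1')$ with respect to $(B_1,B_1')$ is at most
$$\int_0^1\frac{\E\big(|\alpha_t|^2+|\alpha_t'|^2
-2\rho\langle\alpha_t,\alpha_t'\rangle\big)}{2(1-\rho^2)}\,dt
\leq\frac{(1+\rho^2)S-\rho\langle b_u,b_v\rangle}{1-\rho^2}.$$
Since $\E\log(u(X_1)v(X_1'))=S$, the Gibbs variational inequality yields
$$\log\E_\rho\,u(x)v(y)\geq S-
\frac{(1+\rho^2)S-\rho\langle b_u,b_v\rangle}{1-\rho^2},$$
which is the assertion.
\end{proof}

Let $K$ be unconditional, that is, invariant under changes of signs of
the coordinates. Following Pisier's use of interpolation in \cite{P3}, we
move $K$ slightly towards $D_n$. For $0<\eta\leq1/2$, let
$$K_\eta=\{x:\ |x_i|\leq u_i^{1-\eta}v_i^{\eta}\ \hbox{for all $i$, for some }
u\in K\cap\R_+^n,\ v\in D_n\cap\R_+^n\}.$$
Concavity of the weighted geometric mean shows that $K_\eta$ is an
unconditional convex body. We record three properties.
\begin{itemize}
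\item[(a)] If $x\in K_\eta$ and $y\in(K^o)_\eta$, then
$\sum_i|x_iy_i|\leq1$. This is H\"older's inequality.
\item[(b)] Let $1/p=1-\eta/2$. If $F$ is a random vector in $K_\eta$, then
$(\|F_i\|_{L_p})_{i\leq n}\in K_\eta$. Indeed,
$(u_i^{1-\eta}v_i^\eta)^p$ is a weighted geometric mean of $u_i$ and
$v_i^2$. Thus the set $\{(|x_i|^p)_i:x\in K_\eta\}$ is convex, and it is
compact.
\item[(c)] If $0\neq x\in K$, then $|x|^{-\eta}x\in K_\eta$. Take
$u_i=|x_i|$ and $v_i=|x_i|/|x|$.
\end{itemize}

The next estimate is a dimension-free counterpart of Pisier's
$\sqrt{\log n}$ bound for lattices \cite{P2}.

\begin{lemma}\label{lattice}
After replacing $K$ by its image under a positive diagonal operator,
$$w(K_\eta)\,w((K^o)_\eta)\leq16\,n/\sqrt\eta .$$
\end{lemma}

\begin{proof}
For positive diagonal $T$ we have $(TK)_\eta=T^{1-\eta}K_\eta$. We may
therefore assume that $w(K_\eta)$ is minimal among the images of $K_\eta$
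under positive diagonal operators of determinant $1$.

Let $F$ and $G$ be the gradients of the support functions of $K_\eta$ and
$(K^o)_\eta$. They exist almost everywhere and take values in these
bodies. Put
$$a_i=\E\,F_i(g)g_i,\qquad a_i'=\E\,G_i(g)g_i .$$
By homogeneity, $\sum a_i=w(K_\eta)$ and $\sum a_i'=w((K^o)_\eta)$.
Differentiating at the minimum shows that all the $a_i$ are equal. So it
suffices to prove $\sum a_ia_i'\leq16/\sqrt\eta$.

By unconditionality and convexity, $|F_i|$ is even in every coordinate
and $F_i(x)x_i\geq0$. The same holds for $G$. Fix $i$ with
$a_ia_i'\neq0$, and set
$$u(x)=|F_i(x)|{\mathbf 1}_{\{x_i>0\}},\qquad
v(y)=|G_i(y)|{\mathbf 1}_{\{y_i>0\}}.$$
Then $\E\,u(g)g=\frac12a_ie_i$ and $\E\,v(g)g=\frac12a_i'e_i$. Jensen's
inequality gives
$$\Ent u\leq\frac1{p-1}\log\E\,\bar u^p=\frac2\eta\log\|\bar u\|_{L_p},$$
and similarly for $v$. Apply Lemma \ref{corr} with $\rho=\sqrt\eta/2$,
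and bound each logarithm by its argument. We get
$$\rho\langle b_u,b_v\rangle\leq\E_\rho\,\bar u(x)\bar v(y)
+\|\bar u\|_{L_p}\|\bar v\|_{L_p}.$$
Multiplication by $\E u\,\E v$ gives
$$\frac\rho4\,a_ia_i'\leq\E_\rho|F_i(x)G_i(y)|+\|F_i\|_{L_p}\|G_i\|_{L_p}.$$
By (a) and (b), the sum of the right sides over $i$ is at most $2$.
Therefore $\sum a_ia_i'\leq8/\rho=16/\sqrt\eta$.
\end{proof}

\begin{theorem}\label{unc}
If $X$ is $n$-dimensional and has a 1-unconditional basis, then
$q(X,k)\leq C\,\omega(n,k)$ for $1\leq k<n$.
\end{theorem}

\begin{proof}
John's theorem gives the bound $\sqrt n$, which also settles $k=1$. For
$k\geq2$, put $t=n/k$, $\ell=\lfloor k/2\rfloor$ and
$\eta=1/(2\log(et))$. Place the unit ball $K$ of $X$ in the position of
Lemma \ref{lattice}.

Choose orthogonal subspaces $Z_1,Z_2$ of dimension $\ell$ such that
\eqref{low} holds for $K_\eta$ with $Z_1$, and for $(K^o)_\eta$ with
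$Z_2$. By (c),
\begin{align*}
|x|^{1-\eta}&\leq C\,w(K_\eta)/\sqrt\ell&&(x\in K\cap Z_1^{\perp}),\\
|y|^{1-\eta}&\leq C\,w((K^o)_\eta)/\sqrt\ell&&(y\in K^o\cap Z_2^{\perp}).
\end{align*}
Lemmas \ref{two} and \ref{lattice} now give
$$q(X,k)\leq\Big(\frac{C_1t}{\sqrt\eta}\Big)^{1/(1-\eta)}
\leq C_2\,t\log^{1/2}(et).$$
The last step holds because $(C_1t/\sqrt\eta)^{2\eta}$ is bounded by an
absolute constant.
\end{proof}

\section{General case: bodies without symmetry}

Pisier's $K$-convexity estimate (see \cite[Chapter 2]{P1}) can be viewed
as a bound on the derivative at $0$ of a function which is bounded on
$[-1,1]$ and close to a polynomial of low degree. Without symmetry, the
function in question is only bounded from above. We choose it to be the
correlation of the gradients of two convex functions. It is then
monotone, and this supplies a lower bound on $[0,1)$.

\begin{lemma}\label{mono}
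Let $h,h'$ be convex Lipschitz functions on $\R^n$. Then
$$\varphi(\rho)=\E_\rho\langle\nabla h(x),\nabla h'(y)\rangle$$
is nondecreasing on $(-1,1)$.
\end{lemma}

\begin{proof}
If $h,h'$ are smooth and their derivatives of positive order are bounded,
Gaussian integration by parts gives
$$\varphi'(\rho)=\E_\rho\operatorname{tr}\big(\nabla^2h(x)\nabla^2h'(y)\big).$$
This is nonnegative, since both Hessians are positive semidefinite.

In general, take $0<\tau<1$ and replace $h$ by
$\E\,h(\tau\,\cdot+\sqrt{1-\tau^2}\,g)$, and likewise for $h'$. These
functions are convex and have the required smoothness. Their correlation
function is $\tau^2\varphi(\tau^2\rho)$. Let $\tau\to1$.
\end{proof}

Every convex body has a volume preserving linear image of minimal mean
width, because $w(TK)\to\infty$ as $\|T\|\to\infty$. We use the isotropic
condition for this position, due to Giannopoulos and Milman \cite{GM2}.

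\begin{theorem}\label{MM}
Let $K\subset\R^n$ be in minimal mean width position, and let $d=d(K)$.
After a translation of $K$,
$$w(K)\,w(K^o)\leq8n\lceil\log_2(4d)\rceil^2.$$
\end{theorem}

\begin{proof}
Let $F=\nabla h_K$. Differentiating $w(e^{tS}K)$ at $t=0$, for every $S$
of trace zero, shows that $\E\,F(g)g^T$ is a multiple of the identity.
Its trace is $w(K)$, so
\begin{equation}\label{iso}
\E\,F(g)g^T=\frac{w(K)}n\,I .
\end{equation}
This identity is unaffected by translations of $K$.

Write $z+{\mathcal E}\subseteq K\subseteq z+d{\mathcal E}$, and let
$s=\E F(g)\in K$. Translate $K$, together with $s$ and $z$, so that the
midpoint of $s$ and $z$ is the origin. By convexity
$\frac12{\mathcal E}\subseteq K$. Since $0\in K$, we also have
$z\in d{\mathcal E}$. Thus
\begin{equation}\label{centre}
-s=z\in K,\qquad K\subseteq2d{\mathcal E},\qquad
K^o\subseteq2{\mathcal E}^o .
\end{equation}

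Let $G=\nabla h_{K^o}$ and $\varphi(\rho)=\E_\rho\langle F(x),G(y)\rangle$.
As $F\in K$ and $G\in K^o$ almost everywhere, $\varphi\leq1$. By
\eqref{centre}, $\varphi(0)=\langle s,\E G\rangle\geq-1$. Lemma
\ref{mono} therefore gives
\begin{equation}\label{bounded}
|\varphi(\rho)|\leq1\qquad(0\leq\rho<1).
\end{equation}

Expand $F$ and $G$ in the orthonormal Hermite basis, with vector
coefficients $\widehat F(\beta)$ and $\widehat G(\beta)$. Then
$$\varphi(\rho)=\sum_{j\geq0}c_j\rho^j,\qquad
c_j=\sum_{|\beta|=j}\langle\widehat F(\beta),\widehat G(\beta)\rangle .$$
By \eqref{iso},
$$c_1=\frac{w(K)}n\,\E\langle G(g),g\rangle=\frac{w(K)w(K^o)}n .$$
The norms with unit balls ${\mathcal E}$ and ${\mathcal E}^o$ are
Hilbertian and dual to each other. Parseval's identity in these norms,
together with \eqref{centre}, gives
$$\sum_j|c_j|\leq\big(\E\|F\|_{\mathcal E}^2\big)^{1/2}
\big(\E\|G\|_{{\mathcal E}^o}^2\big)^{1/2}\leq4d .$$

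Put $N=\lceil\log_2(4d)\rceil$ and $P(t)=\sum_{j\leq N}c_j(t/2)^j$. For
$t\in[0,1]$, inequality \eqref{bounded} yields
$|P(t)|\leq1+4d\,2^{-N}\leq2$. Markov's inequality states that
$\max_{[0,1]}|P'|\leq2N^2\max_{[0,1]}|P|$ for polynomials of degree at
most $N$. Hence $c_1/2=P'(0)\leq4N^2$.
\end{proof}

We finish with Milman's iteration \cite{Mi}.

\begin{theorem}\label{general}
Let $K$ be a convex body in $\R^n$ and $1\leq k<n$. Some affine image $L$
of an affine section of $K$ satisfies $\dim L\geq n-k$ and
$$d(L)\leq C\,\frac nk\log^2\Big(\frac{en}k\Big).$$
\end{theorem}

\begin{proof}
We prove the estimate, with a large constant $A$ in place of $C$, by
induction on $k$. For $k\leq3$ it follows from John's theorem if
$A\geq3$.

Let $k\geq4$ and $t=n/k$. Since $\lfloor k/2\rfloor\geq k/3$, the
inductive hypothesis gives a body $L_0$ of the required type with
$$\dim L_0\geq n-\lfloor k/2\rfloor,\qquad d(L_0)\leq3At\log^2(3et).$$
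Place $L_0$ in the position of Theorem \ref{MM}, and let
$\ell=\lfloor k/4\rfloor$. Note that $2\ell<\dim L_0$. Apply \eqref{low}
to $L_0$ and $L_0^o$ with a random orthogonal pair of $\ell$-dimensional
subspaces. Lemma \ref{two} then gives a projection $L$ of a section of
$L_0$, of dimension at least $n-k$, such that
$$d(L)\leq C\,\frac{w(L_0)w(L_0^o)}\ell\leq C_1t\log^2(2d(L_0))
\leq C_2(\log A)^2\,t\log^2(et).$$
A section of an affine image is an affine image of a section, so $L$ is
again of the required type. Choose $A\geq3$ with $C_2(\log A)^2\leq A$.
This closes the induction.
\end{proof}

\begin{remark}\label{gap}
The same iteration describes the logarithmic gap which remains for normed
spaces. Suppose that every symmetric convex body has a linear image with
$w(K)w(K^o)\leq Cn\log^{\beta}(2d(K))$. Then
$$q(X,k)\leq C_\beta\,\frac nk\log^\beta\Big(\frac{en}k\Big)$$
for every $X$. Pisier's theorem allows $\beta=1$, and Theorem B excludes
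$\beta<1/2$. If $\beta=1/2$ is admissible, then $\omega(n,k)$ is the
exact order for all normed spaces, as Theorems B and C show it to be for
unconditional ones.
\end{remark}

\end{document}
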